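\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,enumitem,hyperref}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
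\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{question}[lemma]{Question}

\begin{document}

\title{Sharp bounds for thin sets in weighted projective stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the largest possible order of magnitude for the number of rational points of bounded height in a thin subset of a weighted projective stack over a number field. We do so for a wide range of weights, including all those whose minimum is divisible by $2$ or $3$. The extremal thin sets come from extracting a root of a coordinate. We also show that a bound proposed by Chan, Loughran and Rome holds if and only if one of the weights is $1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Thin sets}
Let $k$ be a number field, let $n\geq 1$, and let $\ba=(a_0,\dots,a_n)\in\N^{n+1}$ with $a_0\leq\dots\leq a_n$. Put $|\ba|=a_0+\dots+a_n$. For a set $\Omega$ of $k$-points of the weighted projective stack $\P(\ba)$, write
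\[
N(\Omega,B)=\#\{x\in\Omega: H_\ba(x)\leq B\},
\]
where $H_\ba$ is the weighted height. The full set of points has $N(\P(\ba)(k),B)\asymp B^{|\ba|}$ \cite{Deng,BM,Darda}. For ordinary projective space, Cohen \cite{Coh} and Serre \cite[Ch.~13]{Ser} showed that thin sets are smaller than this by a power of $B$. Chan, Loughran and Rome \cite[Thm.~1.1]{CLR} extended their large sieve argument to $\P(\ba)$, obtaining
\begin{equation}\label{eq:CLR}
N(\Omega,B)\ll B^{|\ba|-a_0/2}(\log B)^{\gamma}
\end{equation}
for every thin set $\Omega$, with some $\gamma<1$. This paper is about the correct exponent in \eqref{eq:CLR}. It depends on the divisors of the weights as well as on their sizes.

Let $L$ be a non-zero linear form over $k$ in the variables of some weight $b$, and let $m\geq2$ divide $b$. We call
\begin{equation}\label{eq:root}
\{x\in\P(\ba)(k): L(x)\text{ is an $m$th power in }k\}
\end{equation}
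a \emph{root set}. It is thin, and has $\asymp B^{|\ba|-b+b/m}$ points of height at most $B$ (Lemma~\ref{lem:root}). For $a\geq2$ let $a'$ denote the largest proper divisor of $a$. When $a_0\geq2$, put
\[
\theta=\min_i\,(a_i-a_i'),
\]
so that the largest root sets have $\asymp B^{|\ba|-\theta}$ points. For any $\ba$, put
\[
\tau=\tfrac14\min\{a_i+a_j+a_l: i<j<l,\ a_i\neq a_l\},
\]
with $\tau=\infty$ if there is no such triple. Our main result is the following.

\begin{theorem}\label{thm:main}
Suppose that $a_0\geq2$. There exists $\eta=\eta(\ba)>0$ such that, for every thin set $\Omega\subset\P(\ba)(k)$, there is a finite union $\Omega_0$ of root sets with
\[
N(\Omega\setminus\Omega_0,B)\ll B^{|\ba|-\theta-\eta}+B^{|\ba|-\tau+\epsilon}
\]
for all $\epsilon>0$. In particular, if $\theta<\tau$ then every thin set satisfies
\begin{equation}\label{eq:sharp}
N(\Omega,B)\ll B^{|\ba|-\theta},
\end{equation}
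and this order of magnitude is attained.
\end{theorem}

\begin{remark}\label{rem:range}
We have $\theta\leq a_0-1$ and $\tau\geq(3a_0+1)/4$. For $a_0\geq 2$, the condition $\theta<\tau$ holds in each of the following cases.
\begin{enumerate}[label=(\roman*)]
\item $a_0$ is divisible by $2$ or $3$. Here $\theta\leq 2a_0/3$.
\item $n=1$, or $a_1+a_2\geq3a_0$, or $a_0$ divides all the weights. Here $\tau\geq a_0$.
\item $a_0\leq6$. If $a_0=5$ then either $\tau>4$, or $6$ is a weight and $\theta=3$.
\end{enumerate}
\end{remark}

Together with Theorem \ref{thm:question} below, this sharpens \eqref{eq:CLR} for every weight vector.

\begin{corollary}\label{cor:half}
The bound \eqref{eq:CLR} always holds with $\gamma=0$. If $a_0$ is even, this is best possible. If $a_0$ is odd, the exponent $|\ba|-a_0/2$ can be lowered.
\end{corollary}

Our main tool is a sieve for covers of affine space in lopsided boxes, Theorem~\ref{thm:sieve}. It descends from the square sieve of Heath-Brown \cite{HB84}, as developed by Munshi \cite{Mun} and Heath-Brown--Pierce \cite{HBP}. For cubes over $\Q$, the exponent in its first part was obtained for singular covers by Bonolis--Pierce--Woo \cite{BPW} and Bonolis--Santens--Woo \cite{BSW}, under further hypotheses on the cover or under GRH. Like them we use the stratification of exponential sums, and our sieve weights are essentially those of \cite{BSW}. The covers for which the sieve is too weak are treated by descent, the divisor bound and the determinant method of Bombieri--Pila \cite{BP} and Heath-Brown \cite{HB02}.

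\subsection{Serre's question with weights}
Serre \cite[p.~178]{Ser} asked whether a thin subset of $\P^n(k)$ has $O(B^n(\log B)^{O(1)})$ points of height at most $B$. Buggenhout, Cluckers, Salberger, Santens and Vermeulen \cite{BCSSV} proved this for covers of degree at least $4$; see \cite{survey} for a survey. By analogy, \cite[Question~1.4]{CLR} asks whether
\begin{equation}\label{eq:question}
N(\Omega,B)\ll B^{|\ba|-a_0+\epsilon}.
\end{equation}
We answer this for all weights and all number fields.

\begin{theorem}\label{thm:question}
The bound \eqref{eq:question} holds for all thin sets $\Omega\subset\P(\ba)(k)$ and all $\epsilon>0$ if and only if $a_0=1$.
\end{theorem}

When a weight is repeated, both theorems need \eqref{eq:question} for covers of ordinary projective space of every degree. This is the second part of Theorem \ref{thm:sieve}. We prove it by applying Poisson summation repeatedly, a scheme modelled on Heath-Brown's quadratic large sieve \cite{HB95} and Young's large sieve for rational numbers \cite{Young}. Two steps of the iteration give the exponent $2+1/10$ that Ghosh, Kumar, Mallesham and Singh \cite{GKMS} obtained for del Pezzo surfaces of degree $2$ from a square sieve with composite moduli.

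The iteration needs invariance under ordinary scalar multiplication, and we have found no substitute when three or more weights are close together but not all equal. This is the source of $\tau$. We therefore leave the following open.

\begin{question}
Does \eqref{eq:sharp} remain true when $a_0\geq2$ and $\theta\geq\tau$?
\end{question}

The first such case is $\P(7,7,9)$, where $\theta=6$ and we save $23/4-\epsilon$ in the exponent. Our saving always exceeds $3\theta/4$.

\subsection{Application to level structures on hyperelliptic curves}
Hyperelliptic curves of genus $g$ with a marked Weierstrass point form an open substack of $\P(4,6,\dots,4g+2)$, and $\asymp B^{4g^2+6g}$ of them have height at most $B$. In \cite[Thm.~1.5]{CLR}, the bound \eqref{eq:CLR} is used to show that those with a given level structure have density zero. Here $\theta=2$, so no bound valid for all thin sets can save more than $B^2$. However, level structures do not give rise to root sets, and this lets us double the saving.

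\begin{theorem}\label{thm:level}
Let $g\geq1$, let $l$ be odd, and let $G$ be a proper subgroup of $\mathrm{GSp}_{2g}(\Z/l\Z)$ on which the multiplier is surjective. The number of such curves over $k$ of height at most $B$ for which Galois acts on the $l$-torsion of the Jacobian through a conjugate of $G$ is $O(B^{4g^2+6g-4+\epsilon})$.
\end{theorem}

\subsection{Conventions}
Heights and thin sets are as in \cite[Defs.~2.2, 2.3]{CLR}, with absolute values normalised to satisfy the product formula. Implied constants may depend on $k$, on $\epsilon$, and on the thin set or cover in question. We write $\O$ for the ring of integers of $k$ and $d=[k:\Q]$. The \emph{size} of an algebraic number $z$ is $\|z\|=\max|z'|^d$, the maximum being over its conjugates $z'$. The size of a vector is the largest size of a coordinate.

We use the following standard facts without comment. For $X\geq1$ there are $\asymp X$ elements of $\O$ of size at most $X$, and $O(1+X/\Nm\mathfrak q)$ of them lie in a given class modulo $\mathfrak q$. Non-zero integers have size at least $1$. An affine variety of dimension $w$ and bounded degree has $O(X^w)$ points over $\O$ of size at most $X$, and a hypersurface has $O(X_1\cdots X_r/\min_i X_i)$ such points with $\|x_i\|\leq X_i$. In a fixed number field, a non-zero ideal of norm at most $B^{O(1)}$ has $O(B^\epsilon)$ divisors and $O(B^\epsilon)$ generators of size at most $B^{O(1)}$.

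\subsection{Structure of the paper}
In \S\ref{sec:covers} we pass from thin sets to graded covers of affine space and count points along lines. The sieve is developed in \S\ref{sec:sieve}. In \S\ref{sec:proofs} we treat the remaining covers and prove Theorems \ref{thm:main} and \ref{thm:question}. Theorem \ref{thm:level} is proved in \S\ref{sec:level}.

\section{Thin sets and graded covers}\label{sec:covers}

\subsection{Root sets}

\begin{lemma}\label{lem:root}
The set \eqref{eq:root} is thin and has $\asymp B^{|\ba|-b+b/m}$ points of height at most $B$.
\end{lemma}

\begin{proof}
A graded linear change of variables alters the height by a bounded factor, so we may take $L=x_i$. The substitution $x_i=y^m$ is a finite $\Gm$-equivariant map of degree $m$ between the punctured affine cones. It induces a thin morphism
\[
\P(a_0,\dots,a_i/m,\dots,a_n)\to\P(\ba).
\]
On $k$-points this has image \eqref{eq:root}, is at most $m$-to-one, and preserves heights. Now count all the points of the source \cite{Deng,BM,Darda}.
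\end{proof}

\subsection{Graded covers}

\begin{definition}
Let $\bb=(b_1,\dots,b_r)\in\N^r$ with $b_1\leq\dots\leq b_r$, and grade $k[x]=k[x_1,\dots,x_r]$ by $\deg x_i=b_i$. A \emph{cover of weight $\bb$} is a finite morphism $Z=\Spec R\to\A^r_k$ of degree $\deg Z\geq2$, where $Z$ is normal and geometrically integral and $R=\bigoplus_{j\geq0}R_j$ is a graded extension of $k[x]$. Its \emph{index} is the integer
\[
\gcd(b_1,\dots,b_r)/\gcd\{j:R_j\neq0\}.
\]
For $v\in k^r$, the derivation $\partial_v=\sum v_i\,\partial/\partial x_i$ extends uniquely to $k(Z)$. We call $Z$ \emph{degenerate} if $\partial_vR\subset R$ for some $v\neq0$.
\end{definition}

Given a cover, we always write
\[
X_i=B^{b_i},\quad X=X_1,\quad V=X_1\cdots X_r,\quad \cB=\cB(B)=\{x\in\O^r:\|x_i\|\leq X_i\}.
\]
Let $S_Z$ be the set of $x\in\O^r$ which lift to $Z(k)$. We say that $Z$ \emph{saves $s$} if $\#(S_Z\cap\cB)\ll VB^{-s+\epsilon}$ for all $\epsilon>0$.

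\begin{lemma}\label{lem:split}
After a graded linear change of variables, any cover $Z$ is the product of an affine space and a non-degenerate cover $Z'$, whose weight is a subtuple of $\bb$. If $Z'$ saves $s$ then so does $Z$. A cover in one variable has the form $x_1=cy^m$, with $m\geq2$ dividing $b_1$.
\end{lemma}

\begin{proof}
The vectors $v$ with $\partial_vR\subset R$ form a subspace of $k^r$. It is graded, because $\partial/\partial x_i$ is homogeneous of degree $-b_i$. We may thus assume that it is spanned by the coordinate vectors with indices in some set $I$. The derivations $\partial/\partial x_i$ with $i\in I$ commute, and they are locally nilpotent on $R$ since they lower the degree. By Taylor's formula $R=R'[x_i:i\in I]$, where $R'$ is their common kernel. Then $Z'=\Spec R'$ has the stated properties.

Suppose that $r=1$. The homogeneous fractions of degree $0$ in $k(Z)$ are algebraic over $k$, so they lie in $k$. If $y$ is a homogeneous fraction of least positive degree, then $x_1=cy^m$, and $R=k[y]$ by normality.
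\end{proof}

\begin{lemma}\label{lem:reduction}
Let $\Omega\subset\P(\ba)(k)$ be thin. There are a finite union $\Omega_0$ of root sets and finitely many non-degenerate covers, each with weight a subtuple of $\ba$ of length at least $2$, with the following property. If all these covers save $s\leq a_0$, then $N(\Omega\setminus\Omega_0,B)\ll B^{|\ba|-s+\epsilon}$.
\end{lemma}

\begin{proof}
A point of height at most $B$ has a representative $x\in\O^{n+1}$ whose weighted gcd lies in a fixed finite set of ideals. Thus $\prod_{v\mid\infty}\max_i|x_i|_v^{1/a_i}\ll B$. After scaling by a unit, Dirichlet's theorem gives $\|x_i\|\ll B^{a_i}$ for all $i$. In particular, a proper closed substack contributes $O(B^{|\ba|-a_0})$.

Now consider a dominant thin morphism from an integral stack. Its pullback to $\A^{n+1}\setminus\{0\}$ is integral and $\Gm$-equivariant. Over some invariant dense open set it is finite \'etale of degree at least $2$. If this \'etale cover has a $k$-point then it is geometrically integral, and the normalisation of $\A^{n+1}$ in it is a cover of weight $\ba$. Over the open set, every representative of a point in the image of the thin morphism lifts to this cover. Apply Lemma \ref{lem:split}. The covers $Z'$ in one variable give the root sets.
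\end{proof}

\subsection{Points on lines}
We need a version of \cite[Thm.~15]{HB02} in which one variable may lie in a larger field.

\begin{lemma}\label{lem:curve}
Fix a finite extension $K/k$. Let $\phi\in\O_K[Y,t]$ be monic in $Y$, of bounded degree, with coefficients of size at most $B^{O(1)}$. Suppose that all its irreducible factors over $\bar k$ have degree at least $e$ in $Y$. For $1\leq T\leq B^{O(1)}$, there are $O(T^{1/e}B^\epsilon)$ elements $t\in\O$ with $\|t\|\leq T$ for which $\phi(Y,t)$ has a root $y\in K$.
\end{lemma}

\begin{proof}
Passing to a monic factor and increasing $e$, we may assume that $\phi$ is irreducible over $K$ of degree $e$ in $Y$. The roots $y$ are integers of size at most $B^{O(1)}$. Discard the $O(1)$ zeros of the discriminant of $\phi$ in $Y$. Each remaining value of the discriminant is coprime to one of $O(1)$ fixed primes $\p$ of $k$, unramified in $K$, with $\Nm\p\asymp T^{1/e}B^\epsilon$. For each $\p$ the corresponding pairs $(t,y)$ fall into $O(\Nm\p)$ classes modulo $\p\O_K$.

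Fix a class, with a member $(t_0,y_0)$. By Hensel's lemma, $y$ is given on this class by a power series in $t-t_0$ with $\p$-adically integral coefficients. Evaluate the $s=e\mu$ monomials $t^iy^j$, with $i<\mu$ and $j<e$, at any $s$ points of the class. The resulting determinant is divisible by $\p^{s(s-1)/2}$ and has size $O_\mu(T^{e\mu^2/2}B^{O(\mu)})$. It therefore vanishes once $\mu$ and $B$ are large in terms of $\epsilon$. So the class lies on a second curve of bounded degree, whose degree in $Y$ is less than $e$. By B\'ezout's theorem the class has $O(1)$ points.
\end{proof}

Let $Z$ be a cover and $v\in\O^r\setminus\{0\}$. Take linear coordinates, not necessarily graded, in which $v$ is the last basis vector. Let $F$ be the algebraic closure of $k(x_1,\dots,x_{r-1})$ in $k(Z)$, and put $e(v)=[k(Z):F(x_r)]$. This divides $\deg Z$. It is the degree of each geometric component of $Z$ over the generic line in direction $v$.

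\begin{lemma}\label{lem:lines}
Let $Z$ be a cover.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There is some $v$ with $e(v)=\deg Z$. If $Z$ is non-degenerate, then $e(v)\geq2$ for all $v$.
\item Put $T=\min\{X_i:v_i\neq0\}$. There is a constant $c$ such that, for every set $E\subset\O^r$ stable under translation by $\O v$,
\[
\#(S_Z\cap E\cap\cB)\ll V/X+T^{-1+1/e(v)}B^\epsilon\,\#(E\cap\cB(cB)).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim is Bertini's irreducibility theorem. If $e(v)=1$ then $R=R'[x_r]$, where $R'$ is the integral closure of $k[x_1,\dots,x_{r-1}]$ in $F$. So $\partial_vR\subset R$, which proves (i).

Let $\Phi\in\O[Y,x]$ be the monic minimal polynomial of a suitable primitive element of $k(Z)$ lying in $R$. There is a non-zero polynomial $D$, invariant under translation by $v$, such that all irreducible factors of $\Phi(Y,x+tv)$ over $\bar k$ have degree $e(v)$ in $Y$ when $D(x)\neq0$. The zeros of $D$ contribute $O(V/X)$. Every other $x\in S_Z\cap E\cap\cB$ has $\gg T$ representations $x=x'+tv$ with $\|t\|\leq T$ and $x'\in E\cap\cB(cB)$. By Lemma \ref{lem:curve}, each $x'$ occurs $O(T^{1/e(v)}B^\epsilon)$ times.
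\end{proof}

\section{A lopsided polynomial sieve over number fields}\label{sec:sieve}

This section is devoted to the following result.

\begin{theorem}\label{thm:sieve}
Let $Z$ be a non-degenerate cover of weight $\bb=(b_1,\dots,b_r)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $Z$ saves $\min\{b_1,|\bb|/(r+1)\}$.
\item If $b_1=\dots=b_r$ and $Z$ has index $1$, then $Z$ saves $b_1$.
\end{enumerate}
\end{theorem}

In (ii) we divide the grading by $b_1$, so that all the weights are $1$. We call such covers \emph{straight}. They have $r\geq2$ by Lemma \ref{lem:split}. We argue by induction on $r$. By the same lemma, we may assume that every straight cover in fewer than $r$ variables saves $1$.

\subsection{Fourier transforms}
Choose a non-constant weighted homogeneous polynomial $D_0\in\O[x]$ such that $Z$ is \'etale over $U=\{D_0\neq0\}$. Over a finite Galois extension $K/k$, choose a geometrically connected Galois \'etale cover of $U_K$ which dominates $Z_K|_U$, and let $\Gamma$ be its group. If $Z$ is straight then $Z|_U$ descends to $U/\Gm\subset\P^{r-1}$, and we take the Galois cover to descend as well.

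We assume that $K$ contains the Hilbert class field of $k$. A prime $\p$ of $k$ is \emph{admissible} if it splits completely in $K$ and avoids a certain finite set. We will enlarge $K$ and this set finitely many times. For each admissible $\p$ we fix a prime of $K$ above it, which we use to reduce varieties over $K$ modulo $\p$. We also fix a non-trivial additive character $\psi_\p$ of $\F_\p=\O/\p$. For a function $f$ on $\F_\p^r$ put
\[
\hat f(h)=\Nm\p^{-r/2}\sum_{x}f(x)\psi_\p(h\cdot x),\qquad \check f(h)=\hat f(-h).
\]
These transforms are unitary and inverse to each other. Fix a non-trivial irreducible character $\chi$ of $\Gamma$. Put $f_\p(x)=\chi(\Frob_x)$ for $x\in U(\F_\p)$, and $f_\p(x)=0$ otherwise. Below, a \emph{cone} is a closed subvariety stable under ordinary scalar multiplication.

\begin{lemma}\label{lem:fourier}
There are a non-zero multiple $D\in\O[x]$ of $D_0$ and finitely many geometrically irreducible cones in $\A^r_K$, of positive dimension, with the following property. For each admissible $\p$ there are one of these cones $W$, of dimension $w$ say, and a function $g_\p$ on $\F_\p^r$, such that:
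\begin{enumerate}[label=\textup{(\roman*)}]
\item $g_\p$ is supported on $W(\F_\p)$ and $g_\p\ll\Nm\p^{(r-w)/2}$;
\item $\check g_\p=f_\p+O(\Nm\p^{-1/2})$ wherever $D\neq0$;
\item if $W=\A^r$, then $g_\p$ vanishes on the coordinate hyperplanes, and $\hat f_\p=g_\p+O(\Nm\p^{-1/2})$ wherever $D\neq0$;
\item if $W=\A^r$ and $Z$ is straight, then $f_\p$ and $g_\p$ are invariant under $\F_\p^\times$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use three facts about $\ell$-adic complexes.

(F1) On $\A^r$ over a finite field, the Fourier transform, normalised by $[r](r/2)$, is an equivalence which is exact for the perverse $t$-structure and preserves weights \cite[\S2]{KL}. It acts on trace functions by $f\mapsto\pm\hat f$.

(F2) Let $\pi:\mathcal X\to\mathcal T$ be a morphism of separated schemes of finite type over $\Z[1/\ell]$, let $F$ be a function on $\mathcal X$, and let $\cK\in D^b_c(\mathcal X)$. After inverting an integer, there is a stratification of $\mathcal T$ such that, for every finite field and non-trivial additive character $\psi$, the cohomology sheaves of $R\pi_!(\cK\otimes\mathcal L_{\psi(F)})$ are lisse on the strata and have uniformly bounded total rank. This is \cite[Thm.~2.1]{FK}; see also \cite{KL,BKW}.

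(F3) Suppose that a complex in ${}^pD^{\leq-j}$ over $\F_\p$ has weights at most $r$, and that its cohomology sheaves are lisse of bounded total rank on an irreducible subvariety $Y$ of dimension $w$. Then its trace function is $O(\Nm\p^{(r-w-j)/2})$ on $Y$. Indeed, on $Y$ it is concentrated in degrees at most $-w-j$.

Fix a prime $\ell\equiv1\bmod|\Gamma|$ and an isomorphism $\overline{\Q}_\ell\cong\C$. The character $\chi$ is realised over $\Q_\ell$, and gives a lisse $\Q_\ell$-sheaf $\mathcal L$ on a model of $U_K$. Its reduction at an admissible prime is geometrically irreducible and non-constant. By generic base change \cite[\S6.1]{BBD}, there is a complex on a model of $\A^r_K$ whose reduction $\cK_\p$ at each admissible prime is the intermediate extension of $\mathcal L[r]$. Thus $\cK_\p$ is perverse, geometrically simple and pure of weight $r$ \cite[\S\S4.3, 5.3]{BBD}. By (F1), so is its Fourier transform $\hat\cK_\p$. Let $t_\p$ be $(-1)^r$ times the trace function of $\cK_\p$, so that $t_\p=f_\p$ on $U$.

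By (F2), one stratification of $\A^r$ serves for all the $\hat\cK_\p$. We may assume that the strata and their reductions are geometrically irreducible, and that taking their closures commutes with reduction. The support of $\hat\cK_\p$ is irreducible, so it is the reduction of the closure $W$ of a single stratum $Y$. If some $W$ occurs for only finitely many primes, we discard those primes.

We claim that $W$ is a cone. Let $p$ be the characteristic of $\F_\p$. The Frobenius automorphism of the coefficient field $\Q_\ell(\mu_p)$ fixes $\cK_\p$ and takes $\psi_\p(z)$ to $\psi_\p(\ell z)$. Hence the support of $\hat\cK_\p$ is stable under multiplication by $\ell$. This holds for infinitely many $\p$, so $\ell W=W$. The claim follows, as the powers of $\ell$ are Zariski dense in $\Gm$. Also $W\neq\{0\}$, since $\cK_\p$ is not geometrically constant.

If $W=\A^r$, shrink $Y$ to a set $\{D_1\neq0\}$ with $D_1$ divisible by $h_1\cdots h_r$. If moreover $Z$ is straight, then $\cK_\p$ and $\hat\cK_\p$ are invariant under scalars. So $\hat\cK_\p$ is lisse on $\Gm\cdot Y$, and we may replace $D_1$ by its leading form.

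In all cases define $g_\p$ to be $\hat t_\p$ on $Y$ and $0$ elsewhere. Then (iv) is clear, and (i) follows from (F3) with $j=0$. The restriction of a simple perverse sheaf to a proper closed subset of its support lies in ${}^pD^{\leq-1}$. Up to sign, $t_\p-\check g_\p$ is the trace function of the inverse transform of $\hat\cK_\p|_{W\setminus Y}$. This complex lies in ${}^pD^{\leq-1}$ and has weights at most $r$. Up to shift and twist it is of the form in (F2), for the projection $(x',h,x)\mapsto x$ from $\A^r\times(W\setminus Y)\times\A^r$ and the function $h\cdot(x'-x)$. So (F3) with $j=1$ gives $t_\p-\check g_\p\ll\Nm\p^{-1/2}$ on a dense open set independent of $\p$. The same argument applies to $\hat t_\p-\hat f_\p$, which comes from $\cK_\p|_{\A^r\setminus U}$. This gives (ii) and (iii) for a polynomial $D$ over $K$, which we replace by a multiple of its norm to $k$.
\end{proof}

\subsection{Poisson summation}
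Let $P$ be large. Let $\cP_1,\dots,\cP_A$ be disjoint sets of admissible primes with norms in $[P,2P]$, all having the same cone $W$. Assume that each set has $P_0\gg P/\log P$ elements. All side lengths below are at most a fixed power of $P$. Implied constants may depend on this power and on $A$. We write $y\lessapprox z$ if $y\ll P^Cz$ with an exponent $C$ which depends on \emph{neither} of them. For example, $(\log P)^A\lessapprox1$.

Given coefficients $\alpha_\p\ll1$, define for $x\in\O^r$
\begin{align*}
F_j(x)&=\frac1{P_0}\sum_{\p\in\cP_j}\alpha_\p f_\p(x),\\
M_j(x)&=\Big|\frac1{P_0}\sum_{\p\in\cP_j}\alpha_\p\check g_\p(x)\Big|^2+\frac1{P_0^2}\sum_{\p\in\cP_j}\big(1+|\check g_\p(x)|^2\big).
\end{align*}
If $x\in\cB$ and $D(x)\neq0$, then only $O(1)$ of our primes divide $D(x)$. Apply Cauchy's inequality to these primes and Lemma \ref{lem:fourier}(ii) to the others. This gives
\begin{equation}\label{eq:majorant}
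|F_j(x)|^2\ll M_j(x).
\end{equation}
For $J\subset\{1,\dots,A\}$ put $Q=P^{|J|}$ and
\[
\Sigma(J)=\frac1V\sum_{x\in\O^r}\omega(x)\prod_{j\in J}M_j(x),\qquad
\omega(x)=\exp\Big(-\sum_{i,\sigma}|\sigma x_i|^2X_i^{-2/d}\Big),
\]
where $\sigma$ runs over the embeddings $k\to\C$. Note that $\omega\gg1$ on $\cB(cB)$ for any fixed $c$.

Open the squares in $\Sigma(J)$. This gives $\Sigma(J)=\sum_{I\subset J}\Sigma_I$, where $\Sigma_I$ involves two distinct primes $\p_j,\p_j'\in\cP_j$ for each $j\in I$ and one prime $\p_j\in\cP_j$ for each $j\in J\setminus I$. In the latter case the summand is $1+(1+|\alpha_\p|^2)|\check g_\p|^2$. Let $u_\p$ be $\Nm\p^{-r/2}$ times the Fourier transform of this function. By Parseval's identity and Lemma \ref{lem:fourier}(i), the function has mean $O(1)$. Hence $u_\p\ll1$.

Each of our primes has a generator $\varpi_\p$ with $|\sigma\varpi_\p|\asymp P^{1/d}$ for all $\sigma$. Let $q$ be the product of the generators of the primes in a given term. Then $|\sigma q|^d\asymp QQ_1$, where $Q_1=P^{|I|}$. Let $\Delta$ be the absolute discriminant of $k$, let $\mathfrak d$ be the different, and put $\Lambda=(\Delta\mathfrak d^{-1})^r\subset\O^r$. The characters of $(\O/q)^r$ are $x\mapsto\exp(2\pi i\Tr(h\cdot x/\Delta q))$ with $h\in\Lambda$. Poisson summation and the Chinese remainder theorem give
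\begin{equation}\label{eq:poisson}
\Sigma_I=\frac1{P_0^{2|J|}}\sum_{\p_j,\p_j'}\sum_{h\in\Lambda}\omega^*\Big(\frac hq\Big)
\prod_{j\in I}\frac{\alpha_{\p_j}g_{\p_j}(\lambda h)\,\overline{\alpha_{\p_j'}g_{\p_j'}(\lambda h)}}{\Nm(\p_j\p_j')^{r/2}}
\prod_{j\in J\setminus I}u_{\p_j}(\lambda h).
\end{equation}
Here each $\lambda$ is a non-zero scalar modulo the relevant prime, depending on $q$ but not on $h$, and
\[
\omega^*(\xi)=c_1\exp\Big(-c_2\sum_{i,\sigma}|\sigma\xi_i|^2X_i^{2/d}\Big)
\]
for constants $c_1,c_2>0$. With an error smaller than any power of $1/P$, we may restrict \eqref{eq:poisson} to
\begin{equation}\label{eq:dual}
\|h_i\|\leq H_i:=PQQ_1/X_i\qquad(1\leq i\leq r).
\end{equation}

\begin{lemma}\label{lem:direct}
Suppose that $Q\leq X$. Then $\Sigma(J)\lessapprox1/Q$ in each of the following cases.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $Q^2\leq X$.
\item $W=\A^r$ and $Q^{r+1}\leq V$.
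\item $W$ is not a linear subspace defined over $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each tuple $(\p_j,\p_j')_{j\in I}$, count the $h\in\O^r$ in the range \eqref{eq:dual} which lie in $W$ modulo every prime of the tuple. If $W=\A^r$ and $I\neq\emptyset$, count only those with no zero coordinate. Let $\nu$ be the average of this count over the tuples. Since $W$ is a cone, taking absolute values in \eqref{eq:poisson} gives
\[
\Sigma_I\lessapprox Q^{-1}+Q^{-1}Q_1^{1-w}\nu.
\]
So it suffices to prove that $\nu\lessapprox Q_1^{w-1}$. In case (i), and also whenever $I=\emptyset$, we have $H_i\leq P$ and so $\nu\lessapprox1$. Assume from now on that $I\neq\emptyset$. In case (ii) we have
\[
\nu\ll H_1\cdots H_r\lessapprox Q^rQ_1^r/V\leq Q_1^{r-1}.
\]

In case (iii), put $H=PQ_1$. Then $H_i\leq H\leq Q_1^2$. After a linear change of coordinates over $k$, the projection of $W$ to the first $w$ coordinates is finite. We first count the $h$ which lie on $W$ in characteristic $0$. If $W$ is not defined over $k$, they also lie on a different conjugate of $W$, so there are $O(H^{w-1})$ of them. Otherwise $W$ is a non-linear cone over $k$, and its normalisation is a straight cover of $\A^w$ with $w<r$. By induction there are $O(H^{w-1+\epsilon})$ such $h$. Both contributions to $\nu$ are acceptable.

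For the remaining $h$ we use the geometric sieve of Ekedahl \cite{Eke}. For each $i>w$, choose a polynomial $\Phi_i(h_1,\dots,h_w,h_i)$ over $K$ which is monic in $h_i$ and vanishes on $W$. A point $h\notin W$ lies in $W$ modulo only $O(1)$ of our primes. So those with $\Phi_i(h)=0$ for all $i$ give $O(H^w)$ pairs consisting of a point and a tuple. If $\Phi_i(h)\neq0$, choose $h_1,\dots,h_w,h_i$ in $O(H^{w+1})$ ways. The primes of the tuple divide $\Phi_i(h)$, so there are $O(1)$ tuples. Each other coordinate then lies in $O(1)$ classes modulo an ideal of norm at least $Q_1^2\geq H$, and so takes $O(1)$ values. There are thus $O(H^{w+1})$ pairs in all. They contribute $O(H^{w+1}P_0^{-2|I|})\lessapprox Q_1^{w-1}$ to $\nu$.
\end{proof}

\subsection{The iteration}
For straight covers the scalars $\lambda$ in \eqref{eq:poisson} disappear. The dual sum then has the same shape as the original sum, and it is shorter.

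\begin{lemma}\label{lem:iterate}
Suppose that $Z$ is straight and $W=\A^r$, and let $0\leq\vartheta<1$. For all $J$, all $X\geq1$ and all bounded coefficients $\alpha_\p$,
\begin{equation}\label{eq:moment}
X^{-r}\sum_{\|x\|\leq X}\prod_{j\in J}|F_j(x)|^2\lessapprox P^{-|J|}+X^{-\vartheta}.
\end{equation}
The exponent hidden in $\lessapprox$ may depend on $\vartheta$.
\end{lemma}

\begin{proof}
The functions $f_\p$ and $g_\p$ are bounded, invariant under scalars, and zero at the origin. In particular $\check f_\p=\hat f_\p$. By Lemma \ref{lem:fourier}(ii) and (iii), their roles in \eqref{eq:majorant} and \eqref{eq:poisson} may be exchanged. Call $\vartheta$ \emph{good} if \eqref{eq:moment} holds both for $f$ and for $g$. Clearly $0$ is good. We show that if $\vartheta<1$ is good then so is
\[
\vartheta^*=\frac{r-\vartheta}{r+1-2\vartheta}.
\]
This suffices, since $(1-\vartheta^*)^{-1}=(r-1)(1-\vartheta)^{-1}+2$ and $r\geq2$. By symmetry we need only treat $f$.

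As $F_j\ll1$, we may remove elements from $J$. So it is enough to bound the left side of \eqref{eq:moment} by $\lessapprox1/Q$ when $Q\leq X^{\vartheta^*}$. The zeros of $D$ contribute $O(1/X)$. By \eqref{eq:majorant}, it remains to show that $\Sigma_I\lessapprox1/Q$ for each $I\subset J$. The term $h=0$ vanishes unless $I=\emptyset$, and then it is $\lessapprox1/Q$. We are left with $0<\|h\|\leq H:=PQQ_1/X$, and may assume that $H\geq1$.

The functions $g_\p$ and $u_\p$ are invariant under scalars, so we may take every $\lambda$ to be $1$. To separate the primes in $\omega^*(h/q)$, we use for each $\sigma$ the formula
\[
e^{-z}=\frac1{2\pi i}\int_{\Re s=1/\log P}\Gamma(s)z^{-s}\,ds,\qquad z=c_2X^{2/d}|\sigma q|^{-2}\sum_i|\sigma h_i|^2.
\]
The integral of $|\Gamma(s)|$ is $O(\log P)$. Since $h\neq0$, the sum over $i$ lies between two fixed powers of $P$. Hence $z^{-s}$ is the product of a bounded factor independent of $q$ and the bounded factors $|\sigma\varpi_\p|^{2s}$.

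Fix the variables of integration and the primes indexed by $J\setminus I$. The sum over the other primes now factors over $j\in I$. The $j$th factor, including its normalisation $P_0^{-2}$, is
\[
P^{-r}\Big(G_j(h)\overline{G_j'(h)}+O(P_0^{-1})\Big)\ll P^{-r}\big(|G_j(h)|^2+|G_j'(h)|^2+P_0^{-1}\big).
\]
Here $G_j$ and $G_j'$ are sums of the shape $F_j$, formed with $g_\p$ and with bounded coefficients independent of $h$. The error term accounts for the condition $\p_j\neq\p_j'$. Expand the product over $j$, and apply \eqref{eq:moment} for $g$ and $\vartheta$ to each term. This gives
\[
\Sigma_I\lessapprox\frac1Q+\frac{Q_1}{Q}\cdot\frac{H^r}{Q_1^r}\big(Q_1^{-1}+H^{-\vartheta}\big).
\]
Now $H/Q_1=PQ/X\leq P$ and $Q_1H^{-\vartheta}\leq Q_1^{1-\vartheta}(X/Q)^\vartheta\leq Q^{1-2\vartheta}X^\vartheta$. Therefore
\[
\Sigma_I\lessapprox\frac1Q\Big(1+\frac{Q^{r+1-2\vartheta}}{X^{r-\vartheta}}\Big)\leq\frac2Q.\qedhere
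\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:sieve}}
The group $\Gamma$ permutes the sheets of $Z$ transitively. By Jordan's theorem, the set $\Gamma_0$ of elements without a fixed point is non-empty. The class function $1-(|\Gamma|/|\Gamma_0|)1_{\Gamma_0}$ has mean zero, so it is a linear combination of the non-trivial irreducible characters $\chi$. It takes the value $1$ at $\Frob_x$ whenever $x\in S_Z$ and $\p\nmid D_0(x)$.

Let $A_0$ be a large integer. Put $P=B^{1/A_0}$, $A=|\Gamma|b_1A_0$ and $\alpha_\p=1$. By the Chebotarev density theorem and the pigeonhole principle, we may choose $\cP_1,\dots,\cP_A$ so that, for each $\chi$, the cone $W$ is the same for all their primes. Discard the $O(V/X)$ points of $\cB$ at which the polynomial $D$ attached to some $\chi$ vanishes. For each remaining $x\in S_Z\cap\cB$ and each $j$, some $\chi$ has $|F_j(x)|\gg1$. Hence there are a character $\chi$ and a set $J_0$ with $P^{|J_0|}=X$ such that
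\[
M_j(x)\gg|F_j(x)|^2\gg1\qquad(j\in J_0).
\]
Fix $\chi$ and $J_0$, and let $S$ be the set of such $x$. Then $\#S\ll V\Sigma(J)$ for every $J\subset J_0$. There are three cases.

If $W$ is not a linear subspace defined over $k$, then Lemma \ref{lem:direct}(iii) with $J=J_0$ gives $\#S\lessapprox V/X$.

Suppose that $W$ is a proper linear subspace defined over $k$. Choose $v\in\O^r\setminus\{0\}$ orthogonal to $W$. Each $\check g_\p$, and hence each $M_j$, is invariant under translation by $\O v$. The same is true of the set $E=\{x:M_j(x)\geq c_3\text{ for all }j\in J_0\}$, which contains $S$ if $c_3>0$ is small. Lemma \ref{lem:direct}(i), with $J\subset J_0$ as large as possible, gives $\#(E\cap\cB(cB))\lessapprox VX^{-1/2}$. Since $Z$ is non-degenerate, Lemma \ref{lem:lines} saves a further factor $X^{1/2}$. So again $\#S\lessapprox V/X$.

Finally, suppose that $W=\A^r$. Lemma \ref{lem:direct}(ii), with $J$ as large as possible, gives $\#S\lessapprox V/\min\{X,V^{1/(r+1)}\}$. If $Z$ is straight, Lemma \ref{lem:iterate} with $J=J_0$ gives $\#S\lessapprox VX^{-\vartheta}$ for any fixed $\vartheta<1$.

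The factor hidden in $\lessapprox$ is $B^{C/A_0}$, with $C$ independent of $A_0$. Taking $A_0$ large proves the theorem.\qed

\section{Thin sets in weighted projective stacks}\label{sec:proofs}

\subsection{Covers in two variables}

\begin{lemma}\label{lem:two}
A non-degenerate cover of weight $(b_1,b_2)$ and index $1$ saves $b_1$.
\end{lemma}

\begin{proof}
We must show that $\#(S_Z\cap\cB)\ll X_2B^\epsilon$, and may assume that $x_1x_2\neq0$. Put $b=\gcd(b_1,b_2)$ and $c_i=b_i/b$. Then $t=x_1^{c_2}/x_2^{c_1}$ is a non-constant function on the smooth projective curve $C=\Proj R$. A lift of $x$ to $Z(k)$ gives a point $z\in C(k)$. Given $z$ and one coordinate of $x$, there are $O(1)$ choices for the other coordinate.

The point $z$ has height at most $B^{O(1)}$. If $C$ has positive genus, the Mordell--Weil theorem and the canonical height leave $O(B^\epsilon)$ choices for $z$, and we are done. So let $C$ have genus $0$.

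Suppose that $t$ has two distinct geometric zeros. Over a finite extension $K/k$ there is a function $u$ of degree $1$ with its zero at one of them and its pole at the other. Both $u$ and $u^{-1}$ are integral over $K[1/t]$. So, for a fixed $\mu\in\N$, the numbers $\mu x_1^\mu u(z)^{\pm1}$ are integers of $K$ of size at most $B^{O(1)}$. Their product is $\mu^2x_1^{2\mu}$. Given $x_1$, the divisor bound leaves $O(B^\epsilon)$ choices for $u(z)$, and hence for $z$. If $t$ has two distinct poles, the same argument applies with $x_2$ in place of $x_1$.

In the remaining case $k(C)=k(u)$ and $t=cu^e$ for some $c\in k^\times$. Some Laurent monomial in $x_1,x_2$ has degree $b$, and the index is $1$. Hence $k(Z)=k(x_1,x_2,u)$. If $e\mid c_1$, then $k(Z)$ is obtained by adjoining a root of $x_1^{c_2}/c$, and $Z$ is degenerate. Thus $e\nmid c_1$, and likewise $e\nmid c_2$. For all $\p$ outside a fixed finite set, $e$ divides $c_2v_\p(x_1)-c_1v_\p(x_2)$. So $v_\p(x_1x_2)\neq1$ for these primes. This leaves $O(V^{1/2})$ choices for the ideal $(x_1x_2)$, each arising from $O(B^\epsilon)$ points. As $V^{1/2}\leq X_2$, the lemma follows.
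\end{proof}

\subsection{Covers of index greater than one}
For these covers, Lemma \ref{lem:lines} already gives the exponent in \eqref{eq:sharp} up to $\epsilon$. To obtain a power saving beyond it, we need the following estimate.

\begin{lemma}\label{lem:kummer}
Let $m$ be prime. Let $F\in\O[x_1,\dots,x_r]$ be a form of degree prime to $m$ whose irreducible factors have multiplicity less than $m$. Suppose that $F$ is not a constant times a power of a linear form, and that $r=2$ or $m\geq5$. Then, for some $\delta=\delta(m)>0$,
\[
\#\{x\in\O^r:\|x\|\leq X,\ F(x)\text{ is an $m$th power in }k\}\ll X^{r-1+1/m-\delta}.
\]
\end{lemma}

\begin{proof}
We may assume that $F(x)\neq0$, and we may make linear changes of variables over $k$.

\emph{The case $r=2$.} Over a finite extension $K$, write $F=c\prod L_i^{e_i}$ with $0<e_i<m$. Here there are at least two $L_i$, and they are non-proportional integral linear forms, which we may assume all involve $x_1$. The points with $x_2=0$ are negligible, so fix $x_2\neq0$. A prime of $K$ which lies outside a fixed finite set and does not divide $x_2$ divides at most one $L_i(x)$. It therefore does so to a power divisible by $m$. Hence $(L_1(x),L_2(x))$ lies in one of $O(X^\epsilon)$ classes in $(K^\times/K^{\times m})^2$.

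Fix a class and a solution $x^*$ in it. Every solution in the class satisfies
\[
L_i(x^*)^{m-1}L_i(x)=y_i^m\qquad(i=1,2)
\]
with $y_i\in K$. These equations define an extension of $\bar k(x_1)$ with group $\mu_m^2$, generated by $y_1+y_2$. Apply Lemma \ref{lem:curve} to its minimal polynomial, with $e=m^2$. Summing over the classes and over $x_2$ gives $O(X^{1+1/m^2+\epsilon})$ solutions.

\emph{The case $m\geq5$.} In general coordinates, the form $F_0=F(x_1,x_2,0,\dots,0)$ has at least two distinct linear factors over $\bar k$, each of multiplicity less than $m$. Fix $x_3,\dots,x_r$. Then $F$ becomes a polynomial $\phi(x_1,x_2)$ with leading form $F_0$ and coefficients of size $X^{O(1)}$.

Call a line in $\A^2_{\bar k}$ \emph{split} if $\phi$ restricts to an $m$th power on it. Its direction is then a zero of $F_0$, because $m\nmid\deg F_0$. If infinitely many lines $L=\text{constant}$ were split, we would have $\phi=\phi_1(L)\phi_2^m$ for polynomials $\phi_1,\phi_2$ over $\bar k$. The shape of $F_0$ rules this out. So there are finitely many split lines. Their number is bounded in terms of $\deg F$, since being split is a constructible condition. They contribute $O(X)$ points.

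For each other solution of $y^m=\phi(x_1,x_2)$, the integer $my$ is coprime to one of $O(1)$ fixed principal primes $\p$ with $\Nm\p\asymp X^{1/\sqrt m+\epsilon}$. Fix $\p$ and one of the $O(\Nm\p^2)$ classes of $(x_1,x_2,y)$ modulo $\p$. On this class $y$ is a $\p$-adically integral power series in two variables. Consider the $s=m\mu(\mu+1)/2$ monomials $x_1^ix_2^jy^l$ with $i+j<\mu$ and $l<m$. Their determinant at $s$ points of the class has size $O_\mu(X^{m\mu^3/3+O(\mu^2)})$. Its $\p$-adic valuation is at least the sum of the $s$ smallest degrees of monomials in two variables, which is $m^{3/2}\mu^3/3+O(\mu^2)$. So it vanishes when $\mu$ and $X$ are large.

By Cramer's rule, the class is annihilated by a non-zero combination of these monomials with coefficients of size $X^{O_\epsilon(1)}$. Take its resultant with the irreducible polynomial $y^m-\phi$. This puts $(x_1,x_2)$ on a plane curve of degree $O_\epsilon(1)$. Write $(x_1,x_2)=x^*+\varpi u$, where $x^*$ is a point of the class and $\varpi$ is a generator of $\p$ with conjugates of comparable absolute value. Then $\|u\|\ll X/\Nm\p$.

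Each component of the curve over $k$, other than a split line, has $O((X/\Nm\p)^{1/2}X^\epsilon)$ solutions $u$. Indeed, a geometrically reducible component has $O(1)$ rational points. For any other component of degree at least $2$, make its equation monic by a linear substitution and apply Lemma \ref{lem:curve}. For a non-split line, apply that lemma to the restriction of $y^m-\phi$, which is irreducible over $\bar k$ as $m$ is prime. Summing over the classes, the number of $(x_1,x_2)$ is
\[
\ll X+X^{\frac12+\frac3{2\sqrt m}+3\epsilon}.
\]
This suffices, because $1+\frac1m-\frac12-\frac3{2\sqrt m}=\frac{(\sqrt m-1)(\sqrt m-2)}{2m}>0$.
\end{proof}

\begin{lemma}\label{lem:index}
A non-degenerate cover in $r\geq2$ variables of index $m\geq2$ saves $b_1-b_1'+\delta$, for some $\delta=\delta(\bb)>0$.
\end{lemma}

\begin{proof}
Let $b=\gcd(b_1,\dots,b_r)$, and choose a homogeneous fraction $y\in k(Z)$ of degree $b/m$. The elements $1,y,\dots,y^{m-1}$ have distinct degrees modulo $b$, so they are linearly independent over $k(x)$. Let $p$ be the least prime factor of $b_1$. Then
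\[
p\leq m\leq\deg Z,\qquad b_1-b_1'=b_1(1-1/p).
\]
By Lemma \ref{lem:lines} with $E=\O^r$, the cover saves $b_1(1-1/\deg Z)$. This is enough unless $\deg Z=m=p$. In that case $e(v)=p$ for every $v$. Taking $v$ to be the last coordinate vector, we see that $Z$ saves $\min\{b_1,b_r(1-1/p)\}$. This is enough unless all the weights equal $b$.

Now $1,y,\dots,y^{m-1}$ is a basis of $k(Z)$ over $k(x)$, and comparing degrees modulo $b$ shows that $y^m\in k(x)$. It is a quotient of forms, of ordinary degree $1$. Hence $k(Z)=k(x)(F^{1/m})$ for a form $F$ of degree $1$ modulo $m$, whose factors have multiplicity less than $m$. By normality $F^{1/m}\in R$, so $F(x)$ is an $m$th power for every $x\in S_Z$. Since $Z$ is non-degenerate, $F$ is not a constant times a power of a linear form. If $r=2$ or $m\geq5$ we apply Lemma \ref{lem:kummer}. Otherwise $r\geq3$ and $p\leq3$, and Theorem \ref{thm:sieve}(i) saves at least $3b_1/4>b_1(1-1/p)$.
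\end{proof}

\subsection{Proofs of the main results}
Let $Z$ be one of the covers in Lemma \ref{lem:reduction}. If its index is at least $2$, then Lemma \ref{lem:index} applies. If its index is $1$, we claim that
\begin{equation}\label{eq:indexone}
Z\text{ saves }\min\{a_0,\tau\}.
\end{equation}
This follows from Lemma \ref{lem:two} if $r=2$, and from Theorem \ref{thm:sieve}(ii) if all the $b_i$ are equal. Otherwise $r\geq3$ and $b_1\neq b_r$. Then $b_1+b_2+b_r\geq4\tau$, so
\[
|\bb|\geq4\tau+(r-3)a_0\geq(r+1)\min\{a_0,\tau\},
\]
and Theorem \ref{thm:sieve}(i) gives \eqref{eq:indexone}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have $a_0\geq\theta+1$ and $b_1-b_1'\geq\theta$. By Lemma \ref{lem:index} and \eqref{eq:indexone}, every cover in Lemma \ref{lem:reduction} saves $\min\{\theta+2\eta,\tau\}$ for some $\eta=\eta(\ba)\in(0,1/2]$. This proves the first bound. The remaining assertions follow from Lemma \ref{lem:root}.
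\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:question}]
If $a_0\geq2$, the root set with $L=x_0$ and $m=a_0$ has $\gg B^{|\ba|-a_0+1}$ points, so \eqref{eq:question} fails. If $a_0=1$ then $\tau\geq1$, so every cover in Lemma \ref{lem:reduction} saves $1$. Each root set has $O(B^{|\ba|-1})$ points, and \eqref{eq:question} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:half}]
For $a_0=1$ use Theorem \ref{thm:question}. For $a\geq2$ we have $a-a'\geq a/2$, with equality exactly when $a$ is even. Thus, for $a_0\geq2$, we have $\theta=a_0/2$ if $a_0$ is even and $\theta>a_0/2$ otherwise. Since $\tau>a_0/2$, the result follows from Theorem \ref{thm:main} and Lemma \ref{lem:root}.
\end{proof}

\section{Level structures on hyperelliptic curves}\label{sec:level}

\begin{proof}[Proof of Theorem \ref{thm:level}]
Let $\bb=(4,6,\dots,4g+2)$, so that $r=2g$ and $|\bb|=4g^2+6g$. View $\A^r$ as the space of monic polynomials of degree $2g+1$ with no term of degree $2g$, and let $\Delta$ now denote their discriminant. By \cite[Lems.~5.2, 5.3]{CLR}, the curves to be counted are represented by points of $S_Z$, for a cover $Z$ of weight $\bb$ which is \'etale over $\{\Delta\neq0\}$. It suffices to show that every such cover saves $4$.

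Affine space over $\bar k$ is simply connected and $\Delta$ is absolutely irreducible. So, by purity, the branch locus of $Z$ is exactly $\{\Delta=0\}$. At a general point of this locus, with double root $\alpha$, the tangent hyperplane consists of the polynomials vanishing at $\alpha$. No non-zero vector lies in all these hyperplanes. Hence the branch locus is not a cylinder, and $Z$ is non-degenerate by Lemma \ref{lem:split}.

If $g\geq2$ then $|\bb|/(r+1)>4$, and Theorem \ref{thm:sieve}(i) applies. If $g=1$ and the index is $1$, then Lemma \ref{lem:two} applies. Suppose that $g=1$ and the index is $2$. We cannot have $\deg Z=2$, since then $R=k[x][\sqrt{c\Delta}]$, and $\sqrt{c\Delta}$ has even weight $6$. So the even part of $R$ defines a cover of degree $\frac12\deg Z\geq2$. It has index $1$, is \'etale over $\{\Delta\neq0\}$, and is dominated by $Z$. It saves $4$ by the previous case, and hence so does $Z$.
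\end{proof}

\begin{thebibliography}{99}

\bibitem{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem{BP} E.~Bombieri and J.~Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. \textbf{59} (1989), 337--357.

\bibitem{BKW} D.~Bonolis, E.~Kowalski and K.~Woo, \emph{Stratification theorems for exponential sums in families}, arXiv:2506.18299.

\bibitem{BPW} D.~Bonolis, L.~B.~Pierce and K.~Woo, \emph{Counting integral points in thin sets of type II: singularities, sieves, and stratification}, arXiv:2505.11226.

\bibitem{survey} D.~Bonolis, L.~B.~Pierce and K.~Woo, \emph{Counting points in thin sets: a survey}, arXiv:2603.23334.

\bibitem{BSW} D.~Bonolis, T.~Santens and K.~Woo, \emph{Integral points on thin sets of type II: a Galois-group-dependent polynomial sieve}, arXiv:2612.18231.

\bibitem{BM} P.~Bruin and I.~Manterola Ayala, \emph{Counting rational points on weighted projective spaces over number fields}, preprint (2023).

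\bibitem{BCSSV} T.~Buggenhout, R.~Cluckers, P.~Salberger, T.~Santens and F.~Vermeulen, \emph{Serre's question on thin sets in projective space}, arXiv:2506.13471.

\bibitem{CLR} S.~Chan, D.~Loughran and N.~Rome, \emph{Thin sets in weighted projective stacks}, arXiv:2602.05705.

\bibitem{Coh} S.~D.~Cohen, \emph{The distribution of Galois groups and Hilbert's irreducibility theorem}, Proc. London Math. Soc. \textbf{43} (1981), 227--250.

\bibitem{Darda} R.~Darda, \emph{Rational points of bounded height on weighted projective stacks}, thesis (2021).

\bibitem{Deng} A.-W.~Deng, \emph{Rational points on weighted projective spaces}, preprint (1998).

\bibitem{Eke} T.~Ekedahl, \emph{An infinite version of the Chinese remainder theorem}, Comment. Math. Univ. St. Pauli \textbf{40} (1991), 53--59.

\bibitem{FK} \'E.~Fouvry and N.~Katz, \emph{A general stratification theorem for exponential sums, and applications}, J. reine angew. Math. \textbf{540} (2001), 115--166.

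\bibitem{GKMS} A.~Ghosh, S.~Kumar, K.~Mallesham and S.~K.~Singh, \emph{Bounds for del Pezzo surfaces of degree two}, arXiv:2010.11139.

\bibitem{HB84} D.~R.~Heath-Brown, \emph{The square sieve and consecutive square-free numbers}, Math. Ann. \textbf{266} (1984), 251--259.

\bibitem{HB95} D.~R.~Heath-Brown, \emph{A mean value estimate for real character sums}, Acta Arith. \textbf{72} (1995), 235--275.

\bibitem{HB02} D.~R.~Heath-Brown, \emph{The density of rational points on curves and surfaces}, Ann. of Math. \textbf{155} (2002), 553--595.

\bibitem{HBP} D.~R.~Heath-Brown and L.~B.~Pierce, \emph{Counting rational points on smooth cyclic covers}, J. Number Theory \textbf{132} (2012), 1741--1757.

\bibitem{KL} N.~Katz and G.~Laumon, \emph{Transformation de Fourier et majoration de sommes exponentielles}, Publ. Math. IH\'ES \textbf{62} (1985).

\bibitem{Mun} R.~Munshi, \emph{Density of rational points on cyclic covers of $\P^n$}, J. Th\'eor. Nombres Bordeaux \textbf{21} (2009), 335--341.

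\bibitem{Ser} J.-P.~Serre, \emph{Lectures on the Mordell--Weil theorem}, 3rd ed., Vieweg, 1997.

\bibitem{Young} M.~P.~Young, \emph{The large sieve for self-dual Eisenstein series of varying levels}, Acta Arith. \textbf{214} (2024).

\end{thebibliography}

\end{document}
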